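# The approximation threshold of constrained submodular maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give matching algorithms and value-oracle lower bounds for maximizing a nonnegative, possibly non-monotone, submodular function under constraints. For matroid and cardinality constraints, we characterize the optimal approximation ratios by a variational formula and attain them, up to any ε > 0, in polynomial time. For an arbitrary constraint, the same formula gives a polynomial-query algorithm for the multilinear relaxation and an exponential lower bound for refinements of the constraint. For bases of a matroid with fractional base packing number 1 < ν ≤ 1.88, the optimal ratio is exactly (e−1)(ν−1)/(eν−1).

## 1. Introduction

Let $f:2^{[n]}\to\mathbb R_{\ge0}$ be submodular and given by a value oracle. Its multilinear extension $F(y)$ is the expected value of $f$ on a set containing each $i$ independently with probability $y_i$.

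### Previous results

Without constraints, the optimal ratio for maximizing $f$ is $1/2$ [FMV, BFNS1]. For monotone $f$ under a matroid constraint it is $1-1/e$ [NW, CCPV]. For general $f$ under a matroid or cardinality constraint, no algorithm has been known to be optimal.

Oveis Gharan and Vondrák [OV] proved a ratio of $0.325$ and a hardness bound of $0.478$ for matroids. The ratio later rose to $1/e$ [FNS], $0.401$ [BF] and $4/9$ [AL]. The current record is $2\sqrt3-3\approx0.4641$, due to Aggarwal and Du [AD]. Qi [Q] extended the $0.478$ hardness to cardinality constraints. Feldman and Kuhnle [FK] improved it to $8/17$, and Aggarwal and Lu [AL] to about $0.47044$.

For matroid bases, the relevant parameter is the fractional base packing number $\nu$. This is the largest $\nu$ for which the base polytope contains a point with all coordinates at most $1/\nu$. For $1<\nu\le2$, the best ratio I know of is Vondrák's $\frac12(1-1/\nu)$ [V]. The best hardness bound is $1-e^{-(1-1/\nu)}$, proved in [OV] for $\nu=\ell/(\ell-1)$ with $\ell$ an integer.

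### New results

Call a smooth function on a box **DR** if all its second partial derivatives, including the pure ones, are nonpositive. For $\xi\in(0,1)^m$ and a function $H(u,v)$ on $[0,1]^m\times[0,1]^m$, put
$$\Phi_H(z)=H(z,z),\qquad I_jH(z)=(1-\xi_j)\,\partial_{u_j}H(z,z)-\xi_j\,\partial_{v_j}H(z,z).$$
Call $H$ **$\xi$-balanced** if it is nonnegative and DR, and $I_jH\equiv0$ for every $j$.

To interpret this, suppose block $j$ of a ground set contains a hidden subset of density $\xi_j$. A solution takes a fraction $u_j$ of the hidden part and a fraction $v_j$ of the rest. Balance says that when $u=v$, hidden and other elements have equal marginal values.

For a polytope $Q\subseteq[0,1]^m$, define
$$\gamma(Q)=\inf\Big\{\max_{z\in Q}\Phi_H(z)\ :\ \xi\in Q\cap(0,1)^m,\ H\text{ is }\xi\text{-balanced},\ H(\mathbf1,\mathbf0)=1\Big\}.$$
Let $\alpha_{\rm mat}$ be the infimum of $\gamma(Q)$ over boxes $Q=\prod_j[0,q_j]$. Let $\alpha_{\rm card}$ be its infimum over the sets $Q=\{z\in[0,1]^m:\sum_jn_jz_j\le k\}$. In both cases the dimension is arbitrary and the parameters are positive rationals.

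**Theorem 1 (matroid and cardinality constraints).** Let $\varepsilon>0$.

1. Let $P\subseteq[0,1]^n$ be a down-closed polytope that contains the unit vectors and admits polynomial-time linear optimization. A randomized algorithm finds $y\in P$ with $\mathbb EF(y)\ge(\alpha_{\rm mat}-\varepsilon)\max_PF$ in time $C(\varepsilon)\,\mathrm{poly}(n)$. In particular, it gives ratio $\alpha_{\rm mat}-\varepsilon$ for every matroid. For a cardinality constraint, ratio $\alpha_{\rm card}-\varepsilon$ is achievable in the same time.
2. Ratio $\alpha_{\rm mat}+\varepsilon$ for partition matroids, or $\alpha_{\rm card}+\varepsilon$ for cardinality constraints, requires exponentially many value queries.
3. The number $\alpha_{\rm mat}$ is computable to any given accuracy.

A **refinement** of $Q\subseteq[0,1]^m$ is a constraint on a ground set with blocks $N_1,\dots,N_m$, in which $S$ is feasible when $(|S\cap N_j|/|N_j|)_j\in Q$.

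**Theorem 2 (every constraint).** Let $P\subseteq[0,1]^n$ be any $0/1$ polytope on which no coordinate is constant. With $\mathrm{poly}(n,1/\varepsilon)$ value queries one can find $y\in P$ with $\mathbb EF(y)\ge(\gamma(P)-\varepsilon)\max_PF$. The polynomial does not depend on $P$. Ratio $\gamma(P)+\varepsilon$ on refinements of $P$ requires exponentially many queries.

**Theorem 3 (matroid bases).** For $\nu>1$, put
$$\beta(\nu)=\frac{(e-1)(\nu-1)}{e\nu-1}.$$
For bases of matroids with packing number at least $\nu$, ratio $\min\{\beta(\nu),1/e\}-\varepsilon$ is achievable in time $\mathrm{poly}(n,1/\varepsilon)$. Ratio $\beta(\nu)+\varepsilon$ requires exponentially many queries. Thus $\beta(\nu)$ is the exact threshold for
$$1<\nu\le\frac{e^2-e-1}{e^2-2e}\approx1.880.$$

For example:

| Packing number | Previous range | New range |
|---|---|---|
| $3/2$ | $[0.166,\ 0.284]$ | exactly $0.2791\ldots$ |
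| $2$ (also for two disjoint bases) | $[0.25,\ 0.394]$ | $[0.367,\ 0.388]$ |

**What is not proved.** I have no closed form for $\alpha_{\rm mat}$ or $\alpha_{\rm card}$. Theorem 1 and [AD, AL] give
$$2\sqrt3-3\le\alpha_{\rm mat}\le\alpha_{\rm card}\le0.47044.$$
Theorem 1 closes the gap between algorithms and hardness, but I have not located the thresholds within this interval. The function $C(\varepsilon)$ is computable but enormous. Theorem 2 bounds queries, not running time.

**Method and credit.** The lower bound is Vondrák's symmetry-gap construction [V], which we observe needs only balance and no group action. The algorithms apply online gradient ascent to inequalities of the form
$$aF(o)\le(\text{value of a feasible point built from }x)+\langle g(x),o-x\rangle. \tag{1}$$
This is the upper-linearization framework of Pedramfar and Aggarwal [PA], also used in [AL, AD].

The main new point is a duality: if no inequality (1) holds with coefficient $a$, there is a balanced function that proves hardness at about $a$. Polynomial time comes from reducing this duality to a dimension independent of $n$. The results are analogous in spirit to those of Raghavendra and Steurer for constraint satisfaction [R, RS], but they are unconditional.

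## 2. Tools

A DR function $G$ has a nonincreasing gradient and is concave along nonnegative directions. For $c\ge0$, the difference $G(y+c)-G(y)$ is nonincreasing in $y$. Averaging preserves the DR property, as does an affine substitution with nonnegative linear coefficients. The function $F$ is DR.

If $G\ge0$ is DR on the unit cube and $\lambda,\rho\in[0,1]$, then
$$G(\lambda y)\ge\lambda G(y), \tag{2}$$
$$(1-\rho)y\le y'\le(1-\rho)y+\rho\mathbf1\quad\Longrightarrow\quad G(y')\ge(1-\rho)^2G(y). \tag{3}$$
Both follow from concavity and nonnegativity. For (3), move from $y$ down to $y\wedge y'$ and then up to $y'$. Each move covers at most a $\rho$ fraction of a monotone segment in the cube.

Put $B=f(\emptyset)+\sum_if(\{i\})$. Then $\max f\le B\le(n+1)\max f$. Values and first derivatives of $F$ have unbiased estimators bounded by $B$ that use at most two queries.

Pipage rounding turns a point $y$ of a matroid polytope, or base polytope, into an independent set, or base, of expected value at least $F(y)$ in polynomial time [CCPV, V]. So fractional solutions suffice.

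**Lemma 4 (online gradient ascent [Z]).** Let $P\subseteq[0,1]^n$ be a polytope. Suppose that for each $x\in P$ we can sample a vector with mean $g(x)$ and norm at most $G$. Then $J$ steps of projected gradient ascent produce $x^1,\dots,x^J\in P$ such that, for every fixed $o\in P$,
$$\mathbb E\,\frac1J\sum_s\langle g(x^s),o-x^s\rangle\le G\sqrt{n/J}.$$

*Proof.* With step size $\lambda$ and sample $\hat g^s$,
$$\|x^{s+1}-o\|^2\le\|x^s-o\|^2-2\lambda\langle\hat g^s,o-x^s\rangle+\lambda^2G^2.$$
Sum, take expectations, and set $\lambda=\sqrt{n/J}/G$. ∎

No continuity of $g$ is required. Projections of inverse-polynomial accuracy suffice, and the Frank–Wolfe method computes them using linear optimization.

**Smoothing.** Let $Z$ have independent coordinates with a fixed smooth density supported in $[0,1]$. Define
$$R^\rho(u,v)=\mathbb E\,R\big((1-\rho)u+\rho Z,\ (1-\rho)v+\rho Z\big).$$
This preserves nonnegativity and the DR property, and
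$$I_jR^\rho(z)=(1-\rho)\,\mathbb E\,I_jR((1-\rho)z+\rho Z).$$
By differentiating the density, all partial derivatives of $I_jR^\rho$ of order at most two are $O(\rho^{-2}\|I_jR\|_\infty)$, with an absolute constant.

Write $w_j=\xi_ju_j+(1-\xi_j)v_j$. Every function of $w$ alone has $I_j\equiv0$.

The next lemma removes a small imbalance. It allows an extra variable $t$, which can be omitted.

**Lemma 5 (repair).** Let $\xi\in[\mu,1-\mu]^m$. Let $\phi_1,\dots,\phi_m$ be smooth on $[0,T]\times[0,1]^m$, with all partial derivatives of order $0,1,2$ bounded by $\eta$. There is a DR function $V(t,u,v)$ with
$$I_jV=-\phi_j,\qquad \partial_tV\ge3\eta,\qquad 0\le V\le\eta\,\mathrm{poly}(m,T,1/\mu).$$

*Proof.* Put $s=t+\sum_jw_j$ and $\ell=T+m+1$. Take
$$V=\frac{(m+3)\eta}{\mu^2}\big(1+s(2\ell-s)\big)-\sum_j(u_j-v_j)\phi_j(t,v).$$
The last sum has imbalance $\phi_j$. Its value and $t$-derivative are at most $m\eta$ in absolute value, and its second derivatives are at most $(m+2)\eta$. The first term has value and $t$-derivative at least $(m+3)\eta$, and all its second derivatives are at most $-2(m+3)\eta$. ∎

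## 3. The lower bound

**Proposition 6.** Let $Q$ be a rational polytope, and fix positive rational proportions for the block sizes. Ratio $\gamma(Q)+\varepsilon$ on refinements of $Q$ with these proportions requires $e^{\Omega(n)}$ queries.

*Proof.* Take $\xi$ and $H$ nearly attaining $\gamma(Q)$. Replacing $\xi$ by a nearby rational $\xi'\in Q$ changes $I_jH$ by $(\xi_j-\xi'_j)\partial_j\Phi_H$. By Lemma 5 we may therefore assume that $\xi$ is rational.

Put $d=u-v$ and $Y=H(u,v)-\Phi_H(w)$. On the diagonal $d=0$ we have $Y=0$ and $\partial_{u_j}Y=-\partial_{v_j}Y=I_jH=0$. Hence $Y=O(\|d\|^2)$ and $\nabla Y=O(\|d\|)$.

Choose a smooth $\chi:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. For large $L$, put $\chi_L(d)=\chi(L^{-1}\ln\|d\|)$. Its first derivatives are $O(1/(L\|d\|))$ and its second derivatives are $O(1/(L\|d\|^2))$. Therefore all second derivatives of
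$$\Phi_H(w)+\chi_LY=(1-\chi_L)\Phi_H(w)+\chi_LH$$
are at most $O(1/L)$.

Add $(C/L)\big(m^2-(\sum_jw_j)^2\big)$ for a suitable constant $C$. The result is a nonnegative DR function $\hat H$ with $\hat H(\mathbf1,\mathbf0)\ge1$. For $\|d\|\le e^{-2L}$, it equals a function $\hat\Phi(w)\le\Phi_H(w)+O(1/L)$.

Choose $O_j\subseteq N_j$ uniformly with density $\xi_j$. Their union $O$ is feasible. Let $u_j(S)$ and $v_j(S)$ be the fractions of $O_j$ and $N_j\setminus O_j$ contained in $S$. Then $f(S)=\hat H(u(S),v(S))$ is nonnegative and submodular, and $f(O)\ge1$. Moreover, $w(S)$ is the vector of block densities of $S$, which does not depend on $O$.

For fixed $S$, Hoeffding's inequality gives $\|d(S)\|\le e^{-2L}$ with probability $1-e^{-\Omega(n)}$. Fix the algorithm's coins, count its output as a query, and run it on the oracle $\hat\Phi(w(S))$. These queries do not depend on $O$. If there are at most $e^{cn}$ of them, for small enough $c>0$, a union bound shows that the run on $f$ is identical with probability $1-o(1)$. Since $\hat H$ is bounded, the expected output value is at most $\max_Q\Phi_H+O(1/L)+o(1)$. ∎

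Refinements of a box are partition matroids. Refinements of $\{\sum_jn_jz_j\le k\}$ with block sizes proportional to the $n_j$ are cardinality constraints. This proves Theorem 1(2) and the lower bound in Theorem 2.

## 4. A matching query algorithm for every constraint

We finish the proof of Theorem 2. Let $o$ maximize $F$ on $P$, and write $\gamma=\gamma(P)\le1$. Averaging $2n$ suitable vertices gives $c\in P$ with all coordinates in $[\frac1{2n},1-\frac1{2n}]$. By (3), $F(c)\ge\max f/(4n^2)$. Hence
$$B\le4n^2(n+1)F(o). \tag{4}$$

Fix $x\in P$ and a small $\rho>0$, and put $\xi=(1-\rho)x+\rho c$. Let $R(u,v)$ be any nonnegative DR function on $[0,1]^{2n}$. Smooth it, repair it by Lemma 5, and apply the definition of $\gamma$. Together with (3), this gives
$$\gamma(1-2\rho)R(\mathbf1,\mathbf0)\le\max_{z\in P}R^\rho(z,z)+K\max_i\|I_iR\|_\infty,\qquad K=\mathrm{poly}(n,1/\rho).$$

The right side is a maximum over pairs $(\pi,\theta)$, where $\pi$ is a probability measure on $P$ and $\theta$ is a signed measure on $[n]\times[0,1]^n$ of total variation at most $K$. These pairs form a weak* compact convex set. The functions $R$ form a convex set, and the payoff is affine in each argument and weak* continuous in $(\pi,\theta)$. By the minimax theorem, a single pair satisfies
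$$\gamma(1-2\rho)R(\mathbf1,\mathbf0)\le\int R^\rho(z,z)\,d\pi+\int I_iR(z)\,d\theta(i,z) \tag{5}$$
for **all** $R$. This pair does not depend on $f$ or $o$, so finding it costs no queries.

Put $a=(1-\rho)o+\rho c$ and apply (5) to
$$R(u,v)=F\big((a_iu_i+(1-a_i)v_i)_i\big).$$
We have $R(\mathbf1,\mathbf0)\ge(1-2\rho)F(o)$ and $R^\rho(z,z)\le F(z)+\rho nB$. Most importantly,
$$I_iR(z)=(a_i-\xi_i)\partial_iF(z)=(1-\rho)(o_i-x_i)\partial_iF(z).$$
With $g_i(x)=(1-\rho)\int\partial_iF(z)\,\theta(i,dz)$, inequality (5) becomes
$$\gamma(1-4\rho)F(o)\le\mathbb E_{z\sim\pi}F(z)+\rho nB+\langle g(x),o-x\rangle.$$

Sampling from $|\theta|$ gives a two-query unbiased estimator of $g(x)$ with norm at most $KB$. Run Lemma 4, pick a uniformly random iterate, and output a sample from its measure $\pi$. To avoid questions of measurability, choose $(\pi,\theta)$ only on a finite net of $P$, fine enough that the added error is negligible. By (4), taking $\rho=\varepsilon/\mathrm{poly}(n)$ and $J=\mathrm{poly}(n,1/\var\varepsilon)$ steps proves Theorem 2. ∎

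## 5. Reduction to bounded dimension

To obtain polynomial time, we will group the coordinates of $x$ by size. Very small coordinates cannot be rounded to a common value without losing feasibility. We instead describe them by a multiplier $t$, which scales all of them, and a bit $\sigma$, which records whether their part of the optimum has been added. This section converts such a description into a balanced function.

Fix an integer $N\ge100$. Put $\rho=1/N$, $m=N-1$, and $\xi_j=j/N$ for $1\le j\le m$. For an integer $T\ge2N$, put $L=N(T+2)$.

Let $\mathcal K$ be the convex set of pairs $R=(R_0,R_1)$ of nonnegative DR functions of $(t,u,v)\in[0,T]\times[0,1]^{2m}$ such that:

- their values and first partial derivatives are bounded by $L$ in absolute value;
- $\Delta=R_1-R_0$ is nonincreasing in every variable, and $\Delta\le2$.

Partition $[0,T]\times[0,1]^m$ into cubes of side $h$, and call their vertices *grid points*. The **defects** $D_1(R),D_2(R),\dots$ are the following finitely many linear functionals:

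- (a) for each cube and each $j$, the averages over the cube of $I_jR_0(t,z)$ and of $-I_jR_0(t,z)$;
- (b) for each cube, the average of $(\Delta-\partial_tR_0)(t,z,z)$;
- (c) the number $-\Delta(T,\mathbf1,\mathbf1)$.

**Lemma 7.** Given $N$, one can compute $T$ and $h,\eta\in(0,1]$ with the following property. If $R\in\mathcal K$ has all defects at most $\eta$, then there are a rational $\xi_0\in(0,1/T)$ and a $(\xi_0,\xi)$-balanced function $H$ such that
$$H(\mathbf1,\mathbf0)\ge(1-4\rho)R_1(0,\mathbf1,\mathbf0)$$
and, for all $t\in[0,N]$ and $z\in[0,1]^m$,
$$\Phi_H(\xi_0t,z)\le4\rho+\max\{R_0(t',z',z'):(t',z')\text{ a grid point},\ t'\le t+\rho,\ z'\le z+\rho\mathbf1\}.$$

*Proof.* We will choose $T$ in terms of $N$, and then $h$ and $\eta$ in terms of $N$ and $T$.

**Step 1: remove the defects.** By (c), $-\eta\le\Delta\le2$ everywhere. Replace both functions by
$$\mathbb E\,R_\sigma\big((1-\rho)(t,u,v)+\rho(Z_0,Z,Z)\big),$$
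where $Z_0$ is one more independent smoothing coordinate.

The smoothing kernel and its derivatives of order at most three are bounded in terms of $N$. Approximate the kernel, and its first two derivatives, by constants on each cube. Then (a) and (b) show that for some $\eta'=O_N(\eta+Lh)$, with $\eta'\ge\eta$:

- all derivatives of $I_jR_0$ of order at most two are bounded by $\eta'$;
- $(1-\rho)\Delta\le\partial_tR_0+\eta'$ when $u=v$.

The derivative $(\partial_{u_j}+\partial_{v_j})\Delta$ can be moved onto the kernel, so it is $O(N)$. Both summands are nonpositive, so each is $O(N)$. This bound does not depend on $T$.

Add to both functions the function $V$ from Lemma 5 that cancels the imbalance of $R_0$. Also add $\eta$ to $R_1$. For small $h$ and $\eta$ we have $V\le\rho$. The modified pair satisfies
$$I_jR_0=0,\qquad0\le\Delta\le3,\qquad(1-\rho)\Delta<\partial_tR_0\ \text{ when }u=v.$$

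**Step 2: control the dependence on $t$.** Write $y=(u,v)$, and use subscripts for partial derivatives. For $\theta$ uniform on $[1-\rho,1]$, define
$$G(t,y)=\mathbb E\,R_0(\theta t,y),\qquad\Lambda(t,y)=(1-\rho)^2\,\mathbb E\,\Delta(\theta t,y).$$
Then $G+\kappa\Lambda$ is DR for every $\kappa\in[0,1]$, and $I_jG=0$. The function $\Lambda$ is nonincreasing, and $\Lambda<G_t$ when $u=v$. In particular, $G_t(t,y)\ge G_t(t,\mathbf1,\mathbf1)>0$ everywhere.

Since $\int_{1-\rho}^1t\,|\Delta_t(\theta t,y)|\,d\theta\le3$, we also have
$$0\le\Lambda\le3,\qquad|\Lambda_{y_i}|=O(N),\qquad t\,|\Lambda_t|\le3N. \tag{6}$$
By (3), $(G+\Lambda)(0,\mathbf1,\mathbf0)$ is at least $(1-\rho)^4$ times the original value $R_1(0,\mathbf1,\mathbf0)$.

On the diagonal, $\Lambda-G_t\le-c$ for some $c>0$, by compactness. Choose a smooth $\psi$ with $0\le\psi'\le1$, $\psi(s)\ge s$, and $\psi(s)=0$ for $s\le-c$. Put
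$$\Gamma=G_t+\psi(\Lambda-G_t).$$
Then $\Gamma$ is nonincreasing, $\Gamma\ge\Lambda$, and $\Gamma=G_t$ when $u=v$.

**Step 3: introduce a new block.** Fix a smooth, concave, nondecreasing function $\varphi$ on $[0,\infty)$ that equals the identity on $[0,\frac12]$ and is constant on $[1,\infty)$. Put $\tau(t)=T\varphi(t/T)$. For small $\omega>0$, put $b(d)=\omega(1-e^{-d/\omega})$. Define
$$K(d,t,y)=G+\tau'(t)\big[d\Lambda+b(d)(\Gamma-\Lambda)\big],$$
where $G,\Lambda,\Gamma$ are evaluated at $(\tau(t),y)$. For $t\ge T$, this is a nonnegative DR function of $y$ alone.

Now let $t\le T$ and $0\le d\le1$. Then $K\ge0$. The function
$$K_d=\tau'\big[(1-b')\Lambda+b'\Gamma\big]$$
is nonincreasing in $d$, $t$ and $y$. So every second derivative of $K$ involving $d$ is nonpositive.

As $\omega\to0$, the remaining second derivatives converge uniformly to those of $K^0=G+d\tau'\Lambda$. With $\kappa=d\tau'\in[0,1]$,
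$$\begin{aligned}
K^0_{y_iy_l}&=G_{y_iy_l}+\kappa\Lambda_{y_iy_l}\le0,\\
K^0_{ty_i}&=\tau'(G_{ty_i}+\kappa\Lambda_{ty_i})+d\tau''\Lambda_{y_i}\le CN/T,\\
K^0_{tt}&=(\tau')^2(G_{tt}+\kappa\Lambda_{tt})+\tau''G_t+3\kappa\tau''\Lambda_t+d\tau'''\Lambda\le CN/T^2.
\end{aligned}\tag{7}$$
Here $C$ is absolute. We used (6), the inequality $\tau''G_t\le0$, and the fact that $\tau\ge T/2$ wherever $\tau''\ne0$.

For $(u_0,v_0)\in[0,1]^2$, set $t=v_0/\xi_0$ and $s=w_0/\xi_0=u_0+(1-\xi_0)t$. With $W=\sum_{j=1}^mw_j$, define
$$H=K(u_0-v_0,\,t,\,y)+C'(1-e^{-s/T})(N-W)+\rho\big(1-\tfrac12e^{-s-W}\big).$$
The last two terms are nonnegative, DR and balanced. To show that $H$ is nonnegative and DR, it suffices to consider $t\le T$ and use the coordinates $(u_0,t,y)$.

In this region $s\le2T$ and $N-W\ge1$. So, for a constant $C'$ depending only on $N$, the second term cancels the positive bounds in (7). The third term is at least $\rho/2$. All its second derivatives are bounded above by a negative constant independent of $\omega$ and of $\xi_0\le\frac12$. Also, $K(u_0-\xi_0t,t,y)\to K(u_0,t,y)$ in $C^2$ as $\xi_0\to0$. Choosing first $\omega$ and then $\xi_0$ small makes $H$ nonnegative and DR.

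On the diagonal we have $d=0$. For $j\ge1$, it follows that $I_jH=I_jG=0$. For the new block,
$$I_0H=(1-\xi_0)K_d-\xi_0(K_t/\xi_0-K_d)=K_d-K_t=\tau'(\Gamma-G_t)=0.$$
Thus $H$ is balanced. Also $H(\mathbf1,\mathbf0)\ge(G+\Lambda)(0,\mathbf1,\mathbf0)$, which gives the first claim.

At the diagonal point $(\xi_0t,z)$ with $t\le N$, we have $s=t=\tau(t)$. Hence
$$\Phi_H(\xi_0t,z)\le G(t,z,z)+C'N^2/T+\rho.$$
Choose $T\ge\max\{2N,C'N^3\}$. The value $G(t,z,z)$ is at most $\rho$ plus an average of original values $R_0(t',z',z')$ with $t'\le t+\rho$ and $z'\le z+\rho\mathbf1$. Rounding these points down to the grid costs at most $\rho$ if $(2m+1)Lh\le\rho$. This gives the second claim. All constants used to choose $T$, $h$ and $\eta$ are effective. ∎

## 6. The polynomial-time algorithm

Let $1/\varepsilon\ge10$ be an integer. Write $\alpha=\alpha_{\rm mat}$ in the general case, and $\alpha=\alpha_{\rm card}$ when $P=\{y\in[0,1]^n:\sum_iy_i\le k\}$. Let $o$ maximize $F$ on $P$. For the analysis, normalize $F(o)=1$. Since $P$ contains the unit vectors, $B\le n+1$.

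### 6.1 Scales

Define $\delta_1>\delta_2>\cdots$, all reciprocals of integers, starting from $\delta_1=\varepsilon$. Given $\delta_r$, let $N=1/(\varepsilon\delta_r)$, take $\rho,T,L,h,\eta,\mathcal K$ from Section 5, and choose $\delta_{r+1}\le\rho\eta/L^2$. We use the levels $r=1,\dots,1/\varepsilon$ and suppress the dependence of these parameters on $r$.

Fix $x\in P$. At level $r$, call coordinate $i$ *large* if $x_i\ge\delta_r$, *small* if $x_i<\delta_{r+1}$, and *discarded* otherwise. Let $o^r$ be $o$ with its discarded coordinates set to zero.

The discarded sets at different levels are disjoint. Removing them one after another and using the DR property gives
$$\sum_r\big(F(o)-F(o^r)\big)\le F(o). \tag{8}$$

### 6.2 The pair associated with $x$ and $o$

Fix a level. Assign a large coordinate $i$ to class $j=\lfloor(N-2)x_i\rfloor+1$. Then $0<\xi_j-(1-2\rho)x_i\le\rho$, so
$$a_i:=\xi_j+(1-2\rho)(o_i-x_i)\in[(1-2\rho)o_i,\ (1-2\rho)o_i+\rho].$$
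Define $R^*_\sigma=F(y^\sigma)$, where
$$y^\sigma_i(t,u,v)=\begin{cases}\rho+(1-2\rho)\big(a_iu_j+(1-a_i)v_j\big)&i\text{ large, in class }j,\\(1-\rho)\big((t+\rho)x_i+\sigma o_i\big)&i\text{ small},\\0&i\text{ discarded}.\end{cases}$$
The point $p(t,z)=y^0(t,z,z)$ does not depend on $o$, so the algorithm can compute it.

**The pair $R^*$ belongs to $\mathcal K$.** Both functions are nonnegative and DR, and their difference is nonincreasing. Enlarge the range of each of $t,u_j,v_j$ by $\rho$ at both ends. On this larger box, $y^\sigma$ stays in the unit cube and $y^\sigma\le o+(T+1)x$. By (2) and down-closedness, the values are at most $T+2$. Concavity in each variable then bounds the derivatives on the original box by $(T+2)/\rho=L$. Finally, $y^1(0,\mathbf0,\mathbf0)\le o+x$, which gives $\Delta\le2$.

Applying (3) with parameter $4\rho$ also gives
$$R^*_1(0,\mathbf1,\mathbf0)\ge(1-8\rho)F(o^r). \tag{9}$$

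**Each defect has a linear upper bound.** We claim that
$$D_l(R^*)\le\langle g_l(x),o-x\rangle+\delta_{r+1}L, \tag{10}$$
where $g_l(x)$ does not depend on $o$ and has a polynomial-time unbiased estimator with entries bounded by $B$.

For defects (a) and (b), average the following relations over a cube:
$$I_jR^*_0(t,z)=(1-2\rho)^2\sum_{i\text{ in class }j}(o_i-x_i)\,\partial_iF(p(t,z)),$$
$$(\Delta-\partial_tR^*_0)(t,z,z)\le(1-\rho)\sum_{i\text{ small}}(o_i-x_i)\,\partial_iF(p(t,z)).$$
The second uses concavity along a nonnegative direction.

For (c), number the small coordinates $1,\dots,q$ so that $x_1\ge\dots\ge x_q$. Put
$$c_i=F\big(p(T,\mathbf1)+(1-\rho)\mathbf1_{\{1,\dots,i\}}\big),\qquad\lambda_i=c_i-c_{i-1}.$$
Add the small coordinates of $(1-\rho)o$ one at a time. Multilinearity and the DR property give $\Delta(T,\mathbf1,\mathbf1)\ge\sum_io_i\lambda_i$. Since every $c_i\ge0$, summation by parts gives $\sum_ix_i\lambda_i\ge-\delta_{r+1}c_0\ge-\delta_{r+1}L$. Thus (10) holds with $g_l=-\lambda$, extended by zeros.

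### 6.3 Candidate solutions

We define a set $\mathcal Z$ of grid points such that $p(t,z)/(1+6\varepsilon)\in P$ for all $(t,z)\in\mathcal Z$. We also show that every $R\in\mathcal K$ whose defects are all at most $\eta$ satisfies
$$(1-4\rho)\alpha\,R_1(0,\mathbf1,\mathbf0)\le\max_{(t,z)\in\mathcal Z}R_0(t,z,z)+4\rho. \tag{11}$$

*General case.* Let $\mathcal Z$ consist of the grid points with $t\le1+\rho$ and $z\le\xi+\rho\mathbf1$. Large coordinates satisfy $\rho\le\varepsilon x_i$, so $p(t,z)\le(1+3\varepsilon)x$. Inequality (11) follows from Lemma 7 and the definition of $\alpha_{\rm mat}$, applied to the box with upper corner $(\xi_0,\xi)$.

*Cardinality case.* Let $\mathcal Z$ consist of the grid points with $\sum_ip_i(t,z)\le(1+6\varepsilon)k$. Let $n_j$ be the size of class $j$, and let $X$ be the sum of the small coordinates of $x$. Choose rationals
$$n_j'\in(n_j,\,n_j+\varepsilon k/N],\qquad X'\in[X+\varepsilon k,\,X+2\varepsilon k].$$
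Then $k':=X'+\sum_jn_j'\xi_j\le(1+4\varepsilon)k$.

Take $H$ from Lemma 7, and apply the definition of $\alpha_{\rm card}$ to the constraint $X'z_0/\xi_0+\sum_jn_j'z_j\le k'$. We obtain $(t,z)$ with
$$X't+\sum_jn_j'z_j\le k',\qquad\Phi_H(\xi_0t,z)\ge\alpha H(\mathbf1,\mathbf0).$$
Here $t\le(1+4\varepsilon)/\varepsilon\le N$. Every grid point $(t',z')$ allowed by Lemma 7 satisfies
$$\sum_ip_i(t',z')\le k'+2\rho X+2\rho\sum_jn_j\le(1+6\varepsilon)k.$$
So it belongs to $\mathcal Z$, which proves (11).

### 6.4 Duality

Since $R_1\le L$ and $\alpha\le1$, inequality (11) implies that **every** $R\in\mathcal K$ satisfies
$$(1-4\rho)\alpha\,R_1(0,\mathbf1,\mathbf0)\le\Psi(R):=\max_{\mathcal Z}R_0+4\rho+\frac L\eta\max\{0,D_1(R),D_2(R),\dots\}. \tag{12}$$

The right side is a maximum over distributions on $\mathcal Z$ and vectors $\theta\ge0$ with $\sum_l\theta_l\le L/\eta$. By the minimax theorem, one such choice works for all $R\in\mathcal K$. The defects are bounded by $2L$ in absolute value, so we can round $\theta$ down to a fixed finite grid at a cost of $\rho$. Hence
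$$(1-4\rho)\alpha\,R_1(0,\mathbf1,\mathbf0)\le\max_{\mathcal Z}R_0+5\rho+\sum_l\theta_lD_l(R)\qquad(R\in\mathcal K). \tag{13}$$
The vector $\theta$ depends only on the level $r$ and the set $\mathcal Z$.

Let $A(x)$ be the largest value of $F(p(t,z)/(1+6\varepsilon))$ over all levels and all $(t,z)\in\mathcal Z$. Let $g(x)$ be the average over levels of $\sum_l\theta_lg_l(x)$. Apply (13) to $R^*$ and use (2), (9) and (10). Averaging over levels with (8) gives
$$\alpha-O(\varepsilon)\le A(x)+\langle g(x),o-x\rangle\qquad(x\in P), \tag{14}$$
with an absolute implied constant.

**The algorithm.**

1. Enumerate all tables that assign a vector $\theta$ from the finite grid to each pair consisting of a level and a set of grid points. The number of tables depends only on $\varepsilon$.
2. For each table, run Lemma 4 with the corresponding $g$, for enough steps to make its bound at most $\varepsilon B/(n+1)$.
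3. Estimate $F$ by sampling at all candidates of all iterates, and return the best candidate.

One table satisfies (14), so the expected output value is at least $\alpha-O(\varepsilon)$. The estimators of $g$ have norm $O_\varepsilon(\sqrt n\,B)$, so the running time is $C(\varepsilon)\,\mathrm{poly}(n)$. For a matroid, first delete the loops and finally apply pipage rounding. This proves Theorem 1(1). ∎

### 6.5 Computability

Consider the general case, where $\mathcal Z$ depends only on the level. Let $a_\varepsilon$ be the largest $a\in[0,1]$ such that $aR_1(0,\mathbf1,\mathbf0)\le\Psi(R)$ at every level and for every $R\in\mathcal K$.

By (12), $a_\varepsilon\ge\alpha_{\rm mat}-4\varepsilon$. The argument of Section 6.4 gives ratio $a_\varepsilon-O(\varepsilon)$, so Proposition 6 implies $a_\varepsilon\le\alpha_{\rm mat}+O(\varepsilon)$. It therefore suffices to approximate $a_\varepsilon$.

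First, $\Psi$ has a computable modulus of continuity on $\mathcal K$ in the uniform norm. Only the averages of derivatives need an argument. If $G,G'$ are DR and $\|G-G'\|_\infty\le s^2$, then
$$\partial_iG(p+s\mathbf1)\le\frac{G(p+se_i)-G(p)}s\le\partial_iG'(p)+2s$$
whenever these points lie in the domain. Translation by $s\mathbf1$ preserves the diagonal. By symmetry between $G$ and $G'$, their diagonal averages of $\partial_i$ over a cube differ by $O(s+Lms/h)$.

Second, the tensor Bernstein polynomials of degree $d$ approximate every member of $\mathcal K$ uniformly within $L(T+2m)/\sqrt d$. Their coefficient arrays satisfy the finite-difference versions of the linear inequalities defining $\mathcal K$. Conversely, every pair of arrays satisfying these inequalities defines a member of $\mathcal K$.

Since $\Psi\ge4\rho$, restricting to these arrays for a computably large $d$ changes $a_\varepsilon$ by at most $\varepsilon$. The restricted problem is a finite linear-fractional program with rational data. This proves Theorem 1(3). ∎

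## 7. Matroid bases

We prove Theorem 3. Put $q=1-1/\nu$, so that
$$\frac1{\beta(\nu)}=\frac1q+\frac1{e-1}.$$

### 7.1 The algorithm

Let $P$ be the base polytope, and let $O$ be an optimal base. Delete the loops. Since $\nu>1$, there are no coloops, so (4) holds. Fix a rational $a$ with $0<a\le\min\{\beta(\nu),1/e\}$.

For $x\in P$, define
$$U_i=1-a\Big(1+\frac{1-x_i}{e-1}\Big).$$
Let $c\in P$ have all coordinates at most $1-q$, and put $\theta=a/(e-1)$. The condition $a\le\beta(\nu)$ is equivalent to $(1-\theta)q\ge a$. Hence $\theta x+(1-\theta)c\le U$, so $U$ dominates a point of $P$.

All maximal points of a matroid polytope below a given vector have the same coordinate sum. Starting from $x\wedge U$ and increasing coordinates greedily, we therefore reach a point
$$z\in P,\qquad x\wedge U\le z\le U.$$
Each greedy step is a submodular minimization, so this takes polynomial time.

Since $a\le1/e$, we have $e^{-x_i}\ge a(2-x_i)\ge1-U_i$. Also $e^{-x_i}\ge1-x_i$. Thus $1-z_i\le e^{-x_i}$, and the path
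$$z_i(t)=1-(1-z_i)e^{(1-t)x_i},\qquad0\le t\le1,$$
stays in the unit cube. It ends at $z$ and satisfies $z_i'(t)=x_i(1-z_i(t))$. This is the measured continuous greedy path of [FNS], run backward from $z$. Only its endpoint has to be feasible.

Define
$$g_i(x)=\int_0^1e^{t-1}(1-z_i(t))\,\partial_iF(z(t))\,dt.$$
Concavity along nonnegative directions gives
$$\sum_{i\in O}(1-z_i(t))\,\partial_iF(z(t))\ge F(z(t)\vee\mathbf1_O)-F(z(t)).$$
Also $\sum_ix_i(1-z_i(t))\,\partial_iF(z(t))=\frac d{dt}F(z(t))$. Therefore
$$\begin{aligned}\langle g(x),\mathbf1_O-x\rangle&\ge\int_0^1e^{t-1}F(z(t)\vee\mathbf1_O)\,dt-\Big[e^{t-1}F(z(t))\Big]_0^1\\&\ge\int_0^1e^{t-1}F(z(t)\vee\mathbf1_O)\,dt-F(z).\end{aligned}\tag{15}$$

We use the following fact [BFNS2, Lemma 2.2]. If $h$ is nonnegative and submodular, and a random set $S$ contains each element with probability at most $p$, with arbitrary correlations, then $\mathbb Eh(S)\ge(1-p)h(\emptyset)$.

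We apply it to the whole path at once. Draw $t$ with density $e^{t-1}/(1-1/e)$, and then draw $S$ from the product distribution with marginals $z(t)$. With $\lambda=1-x_i$,
$$(1-1/e)\Pr[i\notin S]=(1-z_i)\,\frac{1-e^{-\lambda}}\lambda,$$
where the fraction is read as $1$ at $\lambda=0$.

The function $\lambda/(1-e^{-\lambda})=\frac\lambda2+\frac\lambda2\coth\frac\lambda2$ is convex. On $[0,1]$ it therefore lies below its chord $1+\lambda/(e-1)$. Since $z_i\le U_i$, we get $(1-1/e)\Pr[i\notin S]\ge a$ for every $i$.

Taking $h(S)=f(O\cup S)$ shows that the integral in (15) is at least $af(O)$. Hence
$$af(O)\le F(z)+\langle g(x),\mathbf1_O-x\rangle.$$
Sampling $t$ gives an unbiased estimator of $g(x)$ with norm at most $\sqrt n\,B$. Apply Lemma 4 and (4), choose a uniformly random iterate, and round its point $z$. This gives ratio $a-\varepsilon$ in time $\mathrm{poly}(n,1/\varepsilon)$.

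### 7.2 The matching lower bound

By continuity of $\beta$, we may increase $\nu$ slightly and assume it is rational.

Let $k$ be large. Take elements $a_1,\dots,a_k$ of type 1, an element $b$ of type 2, and an element $c$ of type 3. Form a random set $O$ as follows:

- include one uniformly random $a_i$;
- include $b$ exactly when $a_1$ is not included;
- independently include $c$ with probability $1/k$.

Every element of type $j$ lies in $O$ with probability $\xi_j$, where $\xi=(1/k,\,1-1/k,\,1/k)$. Put
$$n_3=\frac{q-1/k}{1-2/k},\qquad n_2=1-n_3,\qquad\kappa=1-(1-1/k)^k.$$
Consider the sum of two directed hyperedge cut functions, of the kind used in [OV]:
$$f(S)=kn_2\,\mathbf1[a_1\in S,\ b\notin S]+\frac{n_3}\kappa\,\mathbf1[S\cap\{a_1,\dots,a_k\}\ne\emptyset,\ c\notin S].$$
It is nonnegative and submodular.

Let $H(u,v)=\mathbb E_OF(y)$, where an element $i$ of type $j$ has $y_i=u_j$ if $i\in O$, and $y_i=v_j$ otherwise. On the diagonal, $y$ does not depend on $O$. Thus
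$$I_jH=\sum_{i\text{ of type }j}(\Pr[i\in O]-\xi_j)\,\partial_iF(y)=0,$$
so $H$ is balanced.

The polytope
$$Q=\{z\in[0,1]^3:\ z_1=1/k,\ \ n_2z_2+n_3z_3=1/\nu\}$$
contains $\xi$. At every point of $Q$,
$$\Phi_H(z)=n_2(1-z_2)+n_3(1-z_3)=q.$$
On the other hand, as $k\to\infty$,
$$H(\mathbf1,\mathbf0)=n_2+\frac{n_3(1-1/k)}\kappa\longrightarrow1+\frac q{e-1}.$$
Hence $\gamma(Q)\le\beta(\nu)+o(1)$.

Refine $Q$ with block sizes proportional to $(1,n_2,n_3)$. A feasible set takes exactly a $1/k$ fraction of $N_1$ and a $1/\nu$ fraction of $N_2\cup N_3$. These sets are the bases of a partition matroid with packing number $\nu$. For $\nu=2$, it has two disjoint bases. Proposition 6 completes the proof of Theorem 3. ∎

## References

- [AD] V. Aggarwal, D. Du. A (2√3−3)-approximation for online and offline non-monotone DR-submodular maximization. arXiv:2610.21072, 2026.
- [AL] V. Aggarwal, Y. Lu. Geometry-dependent online and offline approximation for non-monotone DR-submodular maximization. arXiv:2610.00545, 2026.
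- [BF] N. Buchbinder, M. Feldman. Constrained submodular maximization via new bounds for DR-submodular functions. STOC 2024.
- [BFNS1] N. Buchbinder, M. Feldman, J. Naor, R. Schwartz. A tight linear time (1/2)-approximation for unconstrained submodular maximization. FOCS 2012.
- [BFNS2] N. Buchbinder, M. Feldman, J. Naor, R. Schwartz. Submodular maximization with cardinality constraints. SODA 2014.
- [CCPV] G. Calinescu, C. Chekuri, M. Pál, J. Vondrák. Maximizing a monotone submodular function subject to a matroid constraint. SIAM J. Comput., 2011.
- [FK] M. Feldman, A. Kuhnle. Stronger hardness for submodular maximization subject to a matroid constraint. arXiv:2610.07387, 2026.
- [FMV] U. Feige, V. Mirrokni, J. Vondrák. Maximizing non-monotone submodular functions. SIAM J. Comput., 2011.
- [FNS] M. Feldman, J. Naor, R. Schwartz. A unified continuous greedy algorithm for submodular maximization. FOCS 2011.
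- [NW] G. Nemhauser, L. Wolsey. Best algorithms for approximating the maximum of a submodular set function. Math. Oper. Res., 1978.
- [OV] S. Oveis Gharan, J. Vondrák. Submodular maximization by simulated annealing. SODA 2011; arXiv:1007.1632.
- [PA] M. Pedramfar, V. Aggarwal. From linear to linearizable optimization. NeurIPS 2024.
- [Q] B. Qi. On maximizing sums of non-monotone submodular and linear functions. arXiv:2205.15874, 2022.
- [R] P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? STOC 2008.
- [RS] P. Raghavendra, D. Steurer. How to round any CSP. FOCS 2009.
- [V] J. Vondrák. Symmetry and approximability of submodular maximization problems. SIAM J. Comput., 2013; arXiv:1110.4860.
- [Z] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
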